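\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{question}[lem]{Question}
\newtheorem{fact}[lem]{Fact}
\newtheorem{disc}[lem]{Remark}
\newtheorem{constr}[lem]{Construction}
\newtheorem{para}[lem]{}
\numberwithin{equation}{lem}

\newcommand{\ext}{\operatorname{Ext}}
\newcommand{\tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rhom}{\mathbf{R}\!\operatorname{Hom}}
\newcommand{\lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\coker}{\operatorname{Coker}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cata}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\s}{\mathfrak{S}_0}
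\newcommand{\shift}{\mathsf{\Sigma}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}{\overline}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Prescribing relations between semidualizing modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Auslander classes, G-dimension, reflexivity, semidualizing modules, trivial extensions}
\subjclass[2020]{13D05, 13D07, 13D09, 13H10}

\begin{abstract}
Frankild, Sather-Wagstaff, and Taylor asked whether eventual vanishing of
$\ext^i_R(B,C)$, for semidualizing complexes $B$ and $C$, forces $B$ to be
$C$-reflexive. We show that it does not, even for modules with
$\ext^i_R(B,C)=0$ for all $i\geq 1$. There are examples over Artinian local
rings and over reduced complete local rings of every positive dimension.
They come from a realization theorem: given $n$, one can build $n$
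Tor-independent modules for which the list of semidualizing partial tensor
products is arbitrary, over a ring whose semidualizing modules can all be
determined. It follows that every positive even integer is the number of
semidualizing modules of a local ring, that reflexivity is not transitive,
and that homomorphisms of finite G-dimension are not closed under composition.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative noetherian local ring with a dualizing complex $D$,
normalized by $\inf(D)=0$. Avramov, Buchweitz, and \c{S}ega~\cite{ABS}
conjectured that $R$ is Gorenstein when $\ext^i_R(D,R)=0$ for all $i\geq1$.
Both $D$ and $R$ are semidualizing, and $R$ is Gorenstein exactly when $D$ is
$R$-reflexive. This led Frankild, Sather-Wagstaff, and
Taylor~\cite[(1.2), (3.9)]{FST} to questions about arbitrary pairs of
semidualizing complexes. For modules they include the following.

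\begin{question}\label{q}
Let $B$, $B'$, and $C$ be semidualizing modules over a local ring $R$.
\begin{enumerate}[\quad(a)]
\item Is $B$ necessarily $C$-reflexive when $\ext^i_R(B,C)$ vanishes for
$\dim(R)+1$ consecutive positive integers $i$?
\item Is it so when $\ext^i_R(B,C)$ vanishes for every $i\geq 1$?
\item Is it so when $\ext^i_R(B,C)$ vanishes for every large $i$?
\item Is $B\otimes_RB'$ necessarily semidualizing when $\tor^R_i(B,B')$
vanishes for every $i\geq1$?
\end{enumerate}
\end{question}

By~\cite[(1.3)]{FST}, reflexivity does follow once $\rhom_R(B,C)$ is known to
be semidualizing, and~\cite[(1.5)]{FST} treats the case $C=\rhom_R(B,D)$ over
generically Gorenstein rings. B\"ohmler and Marczinzik~\cite{BM} recently
answered part~(a) in the negative, with a computer-verified non-Gorenstein
Artinian algebra satisfying $\ext^1_R(D,R)=0$. Their algebra has
$\ext^2_R(D,R)\neq0$, and its failure of reflexivity does not bear on the other parts.
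Over noncommutative Artin algebras, Tachikawa's conjectures are now known to
fail~\cite{EM,OAI}; those results are not used here.

Our first theorem answers all four parts in the negative; it is proved
in~\ref{pfA}. In this introduction, $k$ is any field that is not algebraic over a
finite field.

\begin{thm}\label{thmA}
Let $d\geq0$ be an integer, and assume that $k$ is algebraically closed if
$d\geq1$. There is a complete Cohen-Macaulay local $k$-algebra $R$ of
dimension $d$, reduced if $d\geq1$, with semidualizing modules $B$, $B'$, and
$C$ such that:
\begin{enumerate}[\quad\rm(a)]
\item $\ext^i_R(B,C)=0$ for all $i\geq1$, but $B$ is not $C$-reflexive;
\item $\tor_i^R(B,B')=0$ for all $i\geq1$, but $B\otimes_RB'$ is not
semidualizing.
\end{enumerate}
\end{thm}

Thus the extra conditions in~\cite[(1.3)]{FST} cannot be dropped, even over
generically Gorenstein rings. The case $d=1$ also answers~\cite[(7.4)]{FST},
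which is part~(d) for complete Cohen-Macaulay rings of positive dimension that are
Gorenstein on the punctured spectrum.

Theorem~\ref{thmA} rests on a special case of our main result, which says that
Tor-independence places no restriction at all on which tensor products are
semidualizing. Its proof is in~\ref{pfB}. We write $[n]=\{1,\ldots,n\}$ and
$(-)^\vee=\Hom_k(-,k)$.

\begin{thm}\label{thmB}
Let $n\geq1$, and let $\G$ be any collection of subsets of $[n]$ with
$\emptyset\in\G$. There are an Artinian local $k$-algebra $R$ and finitely
generated $R$-modules $B_I$, for $I\subseteq[n]$, with $B_\emptyset=R$ and the
following properties.
\begin{enumerate}[\quad\rm(a)]
\item If $I\cap J=\emptyset$, then $B_I\lotimes_RB_J\simeq B_{I\cup J}$.
\item The module $B_I$ is semidualizing if and only if $I\in\G$.
\item The modules $B_I$ and $B_I^\vee$ with $I\in\G$ are pairwise
nonisomorphic, and every semidualizing $R$-module is isomorphic to one of them.
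\item If $k$ is algebraically closed, then $R$ is smoothable.
\end{enumerate}
\end{thm}

Other choices of $\G$ settle further problems. The number of semidualizing
modules of an Artinian local algebra is finite~\cite{CSW}, and it has been asked
whether this number is a power of~$2$ and whether reflexivity is transitive;
see~\cite{Ger,SW}. The second question is tied to the composition question of
Avramov and Foxby~\cite{AF}. The next result is proved in~\ref{pfC}, and
Example~\ref{cancel} answers the three questions in~\cite[(3.10)]{FST}.

\begin{thm}\label{thmC}
\begin{enumerate}[\rm(a)]
\item A positive integer is the number of isomorphism classes of semidualizing
modules of some Artinian local $k$-algebra if and only if it is $1$ or even.
\item Some Artinian local $k$-algebra has semidualizing modules $X$, $Y$, $Z$
such that $X$ is $Y$-reflexive and $Y$ is $Z$-reflexive, but $X$ is not
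$Z$-reflexive.
\item There are homomorphisms of Artinian local $k$-algebras $A'\to A\to R$
such that $A$ is free over $A'$ and $R$ has finite G-dimension over $A$, but
$R$ has infinite G-dimension over $A'$.
\end{enumerate}
\end{thm}

The conjecture of~\cite{ABS} itself, which is the case $B=D$ and $C=R$, is not
settled by these results; see Remark~\ref{open}.

The construction has three stages. In Section~\ref{sec3} we attach a scalar,
called the \emph{type}, to certain graded modules, and we build algebras whose
type differs from that of their duals. The matrices used there, together with
the use of a parameter of infinite order, come from Gasharov and
Peeva~\cite{GP} and Jorgensen and \c{S}ega~\cite{JS1,JS2}; a noncommutative
precursor is due to Schulz~\cite{Sch}. In Section~\ref{sec4} we couple $n$ such
algebras by a complex that detects only the product of their types. This
complex is modeled on the Tate resolutions of~\cite{EFS}.
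Section~\ref{sec5} determines the semidualizing modules of a trivial
extension. Section~\ref{sec6} assembles the proofs, with the help of an
appendix on gradings and smoothings.

\section{Complexes and Auslander Classes}\label{sec2}

From now on $k$ is a field, and unadorned tensor products are over $k$. An
\emph{Artinian local $k$-algebra} is commutative and finite-dimensional, with
residue field $k$. Complexes are indexed homologically unless stated otherwise,
and $\simeq$ denotes isomorphism in the derived category. The kernel of a
minimal free cover of a module $M$ is written $\Omega M$. The trivial extension
$A\ltimes M$ is the ring $A\oplus M$ in which $M$ is an ideal of square zero.

\begin{defn}
A homologically finite $R$-complex $C$ is \emph{semidualizing} if the homothety
$R\to\rhom_R(C,C)$ is an isomorphism. The set of isomorphism classes of
semidualizing modules is denoted $\s(R)$.

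Let $C$ be semidualizing. A homologically finite complex $X$ is
\emph{$C$-reflexive} if $\rhom_R(X,C)$ is homologically bounded and
$X\to\rhom_R(\rhom_R(X,C),C)$ is an isomorphism. The \emph{Auslander class}
$\cata_C(R)$ consists of the homologically bounded complexes $X$ for which
$C\lotimes_RX$ is homologically bounded and
$\gamma_X\colon X\to\rhom_R(C,C\lotimes_RX)$ is an isomorphism.
\end{defn}

\begin{fact}\label{refl}
Let $B$ and $C$ be semidualizing $R$-complexes, and let $X$ be homologically finite.
\begin{enumerate}[\quad(a)]
\item $B$ is $C$-reflexive if and only if $\rhom_R(B,C)$ is
semidualizing~\cite[(1.3)]{FST}.
\item If $B\lotimes_RX\simeq C$, then $B$ is $C$-reflexive if and only if $X$
is semidualizing~\cite[(3.7)]{FST}.
\end{enumerate}
\end{fact}

\begin{fact}\label{dual}
Let $R$ be an Artinian local $k$-algebra, and let $X$ and $Y$ be finitely
generated modules. Adjointness gives
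$\rhom_R(X,Y^\vee)\simeq(X\lotimes_RY)^\vee$. Hence $X$ is semidualizing if and
only if $X^\vee$ is, and in that case $X\lotimes_RX^\vee\simeq R^\vee$. If $R$
is Gorenstein, then $\s(R)=\{[R]\}$; see~\cite[(8.6)]{Chr}.
\end{fact}

\begin{fact}\label{aus}
Let $A$ be an Artinian local $k$-algebra and $C$ a semidualizing $A$-module.
The class $\cata_C(A)$ is a thick subcategory containing $A$. If a module $M$
lies in it, then $\tor_i^A(C,M)=0$ for $i\geq1$, because $\rhom_A(C,-)$
preserves suprema.

If $R$ is a module-finite $A$-algebra, then $R\lotimes_AC$ is semidualizing for
$R$ if and only if $R\in\cata_C(A)$. Indeed, adjointness identifies its
homothety morphism with $\gamma_R$. Finally, a finitely generated $A$-module
has finite G-dimension if and only if it lies in $\cata_{A^\vee}(A)$;
see~\cite[(4.7)]{Chr}.
\end{fact}

We detect membership in Auslander classes with the following standard test.

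\begin{lem}\label{test}
Let $A$ and $C$ be as in Fact~\ref{aus}. Let $U$ be an exact complex of
finitely generated free $A$-modules, and set $M=\coker(U_1\to U_0)$. Then
$M\in\cata_C(A)$ if and only if $C\otimes_AU$ is exact.
\end{lem}

\begin{proof}
Set $M_i=\coker(U_{i+1}\to U_i)$. There are exact sequences
$0\to M_{i+1}\to U_i\to M_i\to0$, and
$\tor_j^A(C,M_i)\cong\HH_{i+j}(C\otimes_AU)$ for $j\geq1$. If $M$ lies in
$\cata_C(A)$, then so does every $M_i$, and $C\otimes_AU$ is exact.

Conversely, assume $C\otimes_AU$ is exact. Then each $C\lotimes_AM_i$ is a
module, so the cone $Z_i$ of $\gamma_{M_i}$ satisfies $\sup(Z_i)\leq1$. The
exact sequences give $Z_i\simeq\shift Z_{i+1}$. Thus
$\sup(Z_0)=\sup(Z_{-r})-r\leq1-r$ for all $r\geq0$, and $Z_0\simeq0$.
\end{proof}

\begin{lem}\label{minimal}
Let $A$ be an Artinian local $k$-algebra, and let $U$ be a complex of free
$A$-modules such that each $\HH_i(k\otimes_AU)$ is finite-dimensional. Then $U$
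is homotopy equivalent to a complex of finitely generated free $A$-modules.
\end{lem}

\begin{proof}
In each $U_i$ choose elements whose residues form a basis of a complement of
the cycles in $k\otimes_AU_i$. These elements and their boundaries have
linearly independent residues. As the maximal ideal is nilpotent, they are part
of a basis of $U$. So they span a contractible subcomplex $K$ that is
degreewise a direct summand. Then $U\to U/K$ is a homotopy equivalence, and
$(U/K)_i$ is free of rank $\dim_k\HH_i(k\otimes_AU)$.
\end{proof}

\section{Separating an Algebra from its Dual}\label{sec3}

The goal of this section is Proposition~\ref{gadget}, which supplies the tensor
factors of our rings. Fix $\alpha\in k^\times$.

\begin{constr}\label{theta}
Set $\Lambda=k[w,z]/(w^2,z^2)$ and
$W=\Lambda/(w+\alpha z)\oplus\Lambda/(w+z)$. Call the generators of the two
summands $x$ and $y$, in this order. Then
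$\Omega W\cong\Lambda/(w-\alpha z)\oplus\Lambda/(w-z)$. Set
$$\Theta=\Lambda\ltimes(W\oplus\Omega W).$$
We grade $\Theta$ so that $w,x,y,z$ have degree $1$ and the generators of
$\Omega W$ have degree $2$. In $\Theta$ we have
$w^2=z^2=x^2=xy=x(w+\alpha z)=y(w+z)=0$. Therefore the matrices
$$p=\begin{pmatrix}w&0\\y&z\end{pmatrix},\qquad
q=\begin{pmatrix}0&x\\0&0\end{pmatrix}$$
satisfy
\begin{equation}\label{pq}
p^2=q^2=pq+\alpha qp=0.
\end{equation}
These are the matrices of~\cite[\S1]{JS2}, over a different ring.
\end{constr}

\begin{defn}\label{type}
Set $\Gamma=k\langle u,v\rangle/(vu-\alpha uv)$, $\Gamma'=\Gamma[u^{-1}]$, and
$\theta=u^{-1}v\in\Gamma'$. For a finite-dimensional graded $\Theta$-module
$N$, let $P(N)$ be the bounded complex of free right $\Gamma$-modules with
$N_i\otimes k^2\otimes\Gamma$ in cohomological degree $i$ and differential
$$p\otimes u+q\otimes v.$$
Here $u$ and $v$ act by left multiplication. The differential has square
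$(pq+\alpha qp)\otimes uv=0$ by~\eqref{pq}. Set
$P'(N)=P(N)\otimes_\Gamma\Gamma'$. The functor $P'$ takes short exact sequences
to degreewise split ones.

We call $N$ \emph{null} if $P'(N)$ is exact, and hence contractible. For
$t\in k^\times$, we say that $N$ has \emph{type $t$} if $P'(N)$ is homotopy
equivalent to a nonzero finite direct sum of shifts of the complex
$$K(t)=(0\to\Gamma'\xrightarrow{\ t-\theta\ }\Gamma'\to0).$$
\end{defn}

\begin{lem}\label{null}
The graded $\Theta$-modules $\Theta$ and $\Theta^\vee$ are null.
\end{lem}

\begin{proof}
Let $N$ be a graded $\Theta$-module that is killed by $x$ and is free over both
$k[w]/(w^2)$ and $k[z]/(z^2)$. The differential of $P'(N)$ is $p\otimes u$. As
$p$ is triangular, $P'(N)$ has a subcomplex with differential $z\otimes u$
whose quotient has differential $w\otimes u$. Both are exact because $u$ is
invertible, so $N$ is null.

The modules $x\Theta$ and $\Theta/x\Theta$ are killed by $x$. Over $\Lambda$
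they are direct sums of copies of $\Lambda$ and of modules $\Lambda/(w+cz)$
with $c\neq0$. So they and their duals satisfy the conditions of the previous
paragraph. It remains to note that extensions of null modules are null.
\end{proof}

Set $S=\Theta\ltimes\Theta^\vee$, graded with $\Theta^\vee$ shifted into
positive degrees. This is a Gorenstein Artinian local $k$-algebra, and $S$ and
$S^\vee$ are null by Lemma~\ref{null}.

\begin{prop}\label{gadget}
For each $a\in k^\times$ there is a nonzero graded $S$-module $Y$ such that the
algebra $A(a)=S\ltimes(Y\oplus\Omega Y)$, viewed as a graded $\Theta$-module,
has type $1$, while $A(a)^\vee$ has type $a$.
\end{prop}

\begin{proof}
Let $Y=Y_0\oplus Y_1$ with $Y_0=Y_1=k^2$. Let $w,x,y,z$ act from $Y_0$ to $Y_1$
by the matrices
$$w=I_2,\qquad x=e_{12},\qquad y=e_{21},\qquad z=\diag(a,1),$$
where the $e_{ij}$ are matrix units. This makes $Y$ a module over
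$\Theta/\Theta_{\geq2}$, and hence over $S$. The only differential of $P'(Y)$
is the block matrix
$$\begin{pmatrix}I_2\,u&e_{12}\,v\\ e_{21}\,u&\diag(a,1)\,u\end{pmatrix}.$$
Row and column operations over $\Gamma'$ turn it into the direct sum of $I_2u$
and
$$\diag(a,1)\,u-e_{21}e_{12}\,v=\diag\bigl(au,\ u(1-\theta)\bigr).$$
So $Y$ has type $1$. On $Y^\vee$ the four elements act by the transposed
matrices, and the same operations give the direct sum of $I_2u$ and
$$\diag(a,1)\,u-e_{12}e_{21}\,v=\diag\bigl(u(a-\theta),\ u\bigr).$$
So $Y^\vee$ has type $a$.

Apply $P'$ to the sequence $0\to\Omega Y\to S^2\to Y\to0$ and to its dual. The
middle terms become contractible, so $\Omega Y$ has type $1$ and
$(\Omega Y)^\vee$ has type $a$. The result follows, since
$A(a)=S\oplus Y\oplus\Omega Y$ as a $\Theta$-module.
\end{proof}

\section{Prescribing Auslander Classes}\label{sec4}

In this section we build an algebra with $2^n$ semidualizing modules, together
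with modules that belong to all of their Auslander classes but one. Assume that
$k$ is not algebraic over a finite field, and fix $\tau\in k^\times$ of
infinite order.

\begin{constr}\label{ringA}
Fix $n\geq1$, and set
$$\beta=\tau^{2^n},\qquad\alpha=\beta^n,\qquad a_j=\tau^{2^{j-1}},\qquad
a_I=\prod_{j\in I}a_j\quad(I\subseteq[n]).$$
The $a_I$ are the powers $\tau^e$ with $0\leq e<2^n$, each occurring once. Hence
\begin{equation}\label{distinct}
a_J=a_I\alpha^m\quad\text{if and only if}\quad J=I\text{ and }m=0.
\end{equation}
Using this $\alpha$ in Section~\ref{sec3}, set $A_j=A(a_j)$ and
$A=A_1\otimes\cdots\otimes A_n$. For $J\subseteq[n]$ set
$$C_J=N_1\otimes\cdots\otimes N_n,\qquad\text{where }
N_j=\begin{cases}A_j^\vee&\text{if }j\in J,\\A_j&\text{if }j\notin J.\end{cases}$$
Thus $C_\emptyset=A$ and $C_{[n]}=A^\vee$. By the K\"unneth formula each $C_J$
is a semidualizing $A$-module, and $C_I\lotimes_AC_J\simeq C_{I\cup J}$ when
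$I\cap J=\emptyset$.
\end{constr}

The next result is the heart of the paper.

\begin{prop}\label{gate}
For each nonempty $I\subseteq[n]$ there is a complex $U$ of finitely generated
free $A$-modules such that $C_J\otimes_AU$ is exact for all $J\neq I$, while
$\bigoplus_i\HH_i(C_I\otimes_AU)$ is nonzero and finite-dimensional.
\end{prop}

\begin{proof}
\emph{Step 1: a functor.} Let $G$ be a graded left module over
$\Gamma^{\otimes n}$. That is, $G$ is a graded vector space with operators
$u_j,v_j$ of degree $1$ such that $v_ju_j=\alpha u_jv_j$ and operators with
different indices commute. Choose invertible, pairwise anticommuting operators
$\gamma_1,\ldots,\gamma_n$ on $k^{2^n}$. For instance, take
$$\gamma_j=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)^{\otimes(j-1)}
\otimes\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\otimes
I_2^{\otimes(n-j)}.$$
Set $V=(k^2)^{\otimes n}\otimes k^{2^n}$. Let $p_j$ and $q_j$ be the images of
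$p$ and $q$ under $\Theta\to A_j\to A$, acting on the $j$th copy of $k^2$ in
$A\otimes V$. The operators $d_j=p_j\otimes u_j+q_j\otimes v_j$ on
$A\otimes V\otimes G$ commute and have square zero. So we obtain a complex
$T(G)$ of free $A$-modules with
$$T(G)_i=A\otimes V\otimes G_{-i},\qquad\partial=\sum_{j=1}^nd_j\gamma_j.$$
The functor $T$ takes short exact sequences to degreewise split ones, and
$k\otimes_AT(G)$ has zero differential.

Fix $J\subseteq[n]$ and write $C_J=N_1\otimes\cdots\otimes N_n$. The space
$C_J\otimes_AT(G)$ is $\zz^n$-graded by the gradings of the $N_j$. Consider the
automorphism that acts in multidegree $(i_1,\ldots,i_n)$ by
$\gamma_1^{i_1}\cdots\gamma_n^{i_n}$. Conjugation by it turns $\partial$ into
$\sum_j(-1)^{i_1+\cdots+i_{j-1}}d_j$. Hence, as a vector space with
differential, $C_J\otimes_AT(G)$ is the direct sum of $2^n$ copies of
\begin{equation}\label{kunneth}
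\bigl(P(N_1)\otimes\cdots\otimes P(N_n)\bigr)\otimes_{\Gamma^{\otimes n}}G.
\end{equation}
By Proposition~\ref{gadget}, the module $N_j$ has type $t_j$, where $t_j=a_j$
for $j\in J$ and $t_j=1$ otherwise. Note that $t_1\cdots t_n=a_J$.

\emph{Step 2: a module.} Let $e_1,\ldots,e_n$ be the standard basis of $\zz^n$,
and set $\one=e_1+\cdots+e_n$ and
$$L=\{b\in\zz^n\mid b_1\equiv\cdots\equiv b_n\pmod n\}.$$
Let $F$ have basis $\{\xi^b\}_{b\in L}$, with $\xi^b$ of degree
$(b_1+\cdots+b_n)/n$. Define
$$u_j\xi^b=\xi^{b+ne_j},\qquad v_j\xi^b=\lambda_j\beta^{b_j}\xi^{b+\one},$$
where $\lambda_1=a_I\beta^{-n(n-1)/2}$ and $\lambda_j=1$ for $j>1$. We have
$v_ju_j=\beta^nu_jv_j=\alpha u_jv_j$. For $l\neq j$ the operator $u_l$ commutes
with $u_j$ and $v_j$, and both $v_jv_l$ and $v_lv_j$ send $\xi^b$ to
$\lambda_j\lambda_l\beta^{b_j+b_l+1}\xi^{b+2\cdot\one}$. So $F$ is a graded
$\Gamma^{\otimes n}$-module on which every $u_j$ is bijective.

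\emph{Step 3: the total homology of $C_J\otimes_AT(F)$ is zero if $J\neq I$,
and it is nonzero and finite-dimensional if $J=I$.} By~\eqref{kunneth} and the
definition of type, this homology is a nonzero finite number of copies of the
Koszul homology of the commuting operators $t_j-\theta_j$ on $F$. Here
$\theta_j=u_j^{-1}v_j$ is the bijection of degree $0$ given by
$$\theta_j\xi^b=\lambda_j\beta^{b_j}\xi^{b+\one-ne_j}.$$
On $F_m$ the product $\theta_1\cdots\theta_n$ is multiplication by
$$\lambda_1\cdots\lambda_n\,\beta^{nm+n(n-1)/2}=a_I\alpha^m.$$
The vectors $\one-ne_j$ generate the lattice of all $b\in L$ with
$\sum_jb_j=0$. Indeed, such a $b$ has the form $r\one+nc$ with $\sum_jc_j=-r$,
and then $b=-\sum_jc_j(\one-ne_j)$. The only relations among these vectors are
the multiples of $\sum_j(\one-ne_j)=0$. Therefore
$$F_m\cong\Delta/(\theta_1\cdots\theta_n-a_I\alpha^m),\qquad\text{where }
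\Delta=k[\theta_1^{\pm1},\ldots,\theta_n^{\pm1}].$$
The Koszul complex over $\Delta$ on the elements $t_j-\theta_j$ resolves a
residue field $k$ of $\Delta$. So the Koszul homology of $F_m$ is
$\tor^\Delta(k,F_m)$, which is the homology of
$$0\to k\xrightarrow{\ a_J-a_I\alpha^m\ }k\to0.$$
The assertion now follows from~\eqref{distinct}.

\emph{Step 4: submodules.} For each nonempty $\sigma\subseteq[n]$, let
$F_\sigma\subseteq F$ be the submodule spanned by the $\xi^b$ such that
$b_i\geq0$ for all $i\notin\sigma$. We claim that $C_J\otimes_AT(F/F_\sigma)$
is exact for every $J$.

Pick $j\in\sigma$. Then $u_j$ is bijective on $F_\sigma$, and hence on
$F/F_\sigma$. Since $v_j$ raises every exponent, it is locally nilpotent on
$F/F_\sigma$. The same holds for $\theta_j$, because $\theta_j^r$ is a scalar
multiple of $u_j^{-r}v_j^r$. As $t_j\neq0$, the operator $t_j-\theta_j$ is
bijective on $F/F_\sigma$. Thus
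$$P(N_j)\otimes_\Gamma(F/F_\sigma)=P'(N_j)\otimes_{\Gamma'}(F/F_\sigma)$$
is exact, where $\Gamma$ acts through the $j$th factor. Tensoring with the
remaining bounded complexes of free modules $P(N_l)$ preserves exactness. So the
claim follows from~\eqref{kunneth}.

\emph{Step 5: finite generation.} Form the \v{C}ech complex
$$\mathcal{C}=\Bigl(0\to\bigoplus_{|\sigma|=1}F_\sigma\to
\bigoplus_{|\sigma|=2}F_\sigma\to\cdots\to F_{[n]}\to0\Bigr)$$
whose maps are inclusions with the usual signs. Let $\widetilde U$ be the total
complex of $T(\mathcal{C})$. The complex $\mathcal{C}$ embeds in the one
obtained by replacing each $F_\sigma$ with $F$. The latter is the cochain complex
of a simplex with coefficients in $F$, so it is homotopy equivalent to $F$. The
quotient is a bounded complex of direct sums of modules $F/F_\sigma$. By Step~4
we get
$$\HH(C_J\otimes_A\widetilde U)\cong\HH(C_J\otimes_AT(F))
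\qquad\text{for every }J.$$

On the other hand, $\HH(k\otimes_A\widetilde U)\cong V\otimes\HH(\mathcal{C})$.
As a complex of vector spaces, $\mathcal{C}$ is a direct sum over $b\in L$. The
summand for $b$ is indexed by the nonempty sets $\sigma$ that contain
$\{i\mid b_i<0\}$. It is exact unless all $b_i$ are nonnegative or all are
negative, and only finitely many such $b$ occur in each degree. Hence each
$\HH_i(k\otimes_A\widetilde U)$ is finite-dimensional. By Lemma~\ref{minimal},
the complex $\widetilde U$ is homotopy equivalent to a complex $U$ of finitely
generated free modules. Step~3 shows that $U$ has the required properties.
\end{proof}

\begin{cor}\label{MI}
For each nonempty $I\subseteq[n]$ there is a finitely generated $A$-module
$M_I$ such that, for all $J\subseteq[n]$:
\begin{enumerate}[\quad\rm(a)]
\item $\tor^A_i(C_J,M_I)=0$ for all $i\geq1$;
\item $M_I\in\cata_{C_J}(A)$ if and only if $J\neq I$.
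\end{enumerate}
In particular, the modules $C_J$ are pairwise nonisomorphic.
\end{cor}

\begin{proof}
The complex $U$ of Proposition~\ref{gate} is exact, since $I\neq\emptyset$ and
$C_\emptyset=A$. Shift it so that $\HH_i(C_I\otimes_AU)=0$ for all $i\geq1$,
and set $M_I=\coker(U_1\to U_0)$. Part~(a) is immediate, and part~(b) follows
from Lemma~\ref{test}.
\end{proof}

\section{Counting Semidualizing Modules}\label{sec5}

We show here that a trivial extension has only the evident semidualizing
modules. Trivial extensions by the residue field were studied in~\cite{NSW}.
The field $k$ in the next theorem is arbitrary.

\begin{thm}\label{classify}
Let $A$ be an Artinian local $k$-algebra, let $M\neq0$ be a finitely generated
$A$-module, and set $R=A\ltimes M$. Let $\mathcal{S}$ be the set of classes
$[C]\in\s(A)$ such that $M\in\cata_C(A)$.
\begin{enumerate}[\quad\rm(a)]
\item Up to isomorphism, the semidualizing $R$-modules are the modules
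$R\otimes_AC$ and $(R\otimes_AC)^\vee$ with $[C]\in\mathcal{S}$.
\item If $M$ is decomposable, then these $2|\mathcal{S}|$ modules are pairwise
nonisomorphic.
\end{enumerate}
\end{thm}

\begin{proof}
(a) The listed modules are semidualizing by Facts~\ref{dual} and~\ref{aus}. For
the converse, let $X$ be a semidualizing $R$-module.

Assume first that $k$ is algebraically closed. Grade $R$ by $R_0=A$ and
$R_1=M$. The module $X$ is indecomposable and $\ext^1_R(X,X)=0$. So
Lemma~\ref{gradable} gives a grading $X=X_0\oplus\cdots\oplus X_h$ with
$X_0\neq0\neq X_h$. There is a nonzero $A$-linear map $X_0\to X_h$, and its
extension by zero is an $R$-linear endomorphism of $X$ of degree $h$. Since
$\Hom_R(X,X)=R$, we get $h\leq1$. Let $X'$ be $X^\vee$ with its degrees raised
by~$1$. By Fact~\ref{dual}, all of $X$, $X'$, and $\HH(X\lotimes_RX')$ are
concentrated in internal degrees $0$ and $1$.

For a complex $Z$ of graded modules, write $Z_{[i]}$ for its strand of internal
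degree $i$. Let $E$ and $E'$ be minimal graded free resolutions of $X$ and
$X'$, and set $P=E_{[0]}$ and $P'=E'_{[0]}$. Then $P$ is a free resolution of
$X_0$ over $A$, and $R\otimes_AP$ is the subcomplex of $E$ spanned by the basis
elements of degree $0$. The quotient $\ol E=E/(R\otimes_AP)$ is a minimal
complex of graded free modules with bases in degrees at least $1$. Its homology
lies in internal degree $1$, because $X$ and $R\otimes_AP$ vanish in higher
degrees. Define $\ol E{}'$ in the same way.

The strands $E'_{[2]}$ and $\ol E_{[2]}$ are exact. Hence the complexes
$$(R\otimes_AP)\otimes_RE'\cong P\otimes_AE'\qquad\text{and}\qquad
\ol E\otimes_R(R\otimes_AP')\cong\ol E\otimes_AP'$$
are exact in internal degree $2$. So is $E\otimes_RE'$. It follows that
$$(\ol E\otimes_R\ol E{}')_{[2]}=\ol E_{[1]}\otimes_A\ol E{}'_{[1]}$$
is exact. This is a minimal complex of free $A$-modules that is bounded below,
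so it is zero. After interchanging $X$ and $X'$ if necessary, we have
$\ol E_{[1]}=0$. Then $\ol E$ is exact and minimal, so $\ol E=0$ and
$X\simeq R\lotimes_AX_0$. The degree $0$ strand of
$$R\simeq\rhom_R(X,X)\simeq\rhom_A(X_0,X)$$
shows that $X_0$ is semidualizing for $A$. Fact~\ref{aus} now gives
$[X_0]\in\mathcal{S}$.

For general $k$, extend scalars to an algebraic closure $k'$. After replacing
$X$ by $X^\vee$ if necessary, $k'\otimes X$ is extended from a semidualizing
$(k'\otimes A)$-module whose Auslander class contains $k'\otimes M$. That module
must be $k'\otimes C$, where $C=A\otimes_RX$. Faithful flatness gives
$[C]\in\mathcal{S}$, and the Noether-Deuring theorem gives $X\cong R\otimes_AC$.

(b) The module $C$ is recovered from $R\otimes_AC$ by applying $A\otimes_R-$.
So it suffices to rule out an isomorphism $R\otimes_AC\cong(R\otimes_AC')^\vee$.
By Fact~\ref{dual}, such an isomorphism yields $R^\vee\cong R\otimes_AZ$ with
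$Z=C\otimes_AC'$. Write $M=M'\oplus M''$ with both summands nonzero. Then
$M'\otimes_AZ$ and $M''\otimes_AZ$ are nonzero submodules of $R\otimes_AZ$ with
zero intersection. This is impossible, as $R^\vee$ has a simple socle.
\end{proof}

\begin{cor}\label{SA}
In Construction~\ref{ringA}, every semidualizing $A$-module is isomorphic to
exactly one $C_J$.
\end{cor}

\begin{proof}
Each ring $A_1\otimes\cdots\otimes A_j\otimes S^{\otimes(n-j)}$ is a trivial
extension of the corresponding ring for $j-1$. The ring for $j=0$ is
Gorenstein. Hence Theorem~\ref{classify}(a) gives $|\s(A)|\leq2^n$. Now apply
Corollary~\ref{MI}.
\end{proof}

\section{Answers to Question~\ref{q} and Related Questions}\label{sec6}

We now prove the theorems from the introduction. The field $k$ is again assumed
not to be algebraic over a finite field.

\begin{para}\label{pfB}
\emph{Proof of Theorem~\ref{thmB}.}
With $A$, $C_I$, and $M_I$ as in Section~\ref{sec4}, set
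$$M=A^2\oplus\bigoplus_{I\notin\G}M_I,\qquad
R=A\ltimes(M\oplus\Omega M),\qquad B_I=R\otimes_AC_I.$$

(a) Corollary~\ref{MI}(a) gives $\tor^A_i(R,C_I)=0$ for all $i\geq1$ and all
$I$. So $B_I\simeq R\lotimes_AC_I$, and for disjoint $I$ and $J$ we have
$$B_I\lotimes_RB_J\simeq R\lotimes_A(C_I\lotimes_AC_J)\simeq B_{I\cup J}.$$

(b) By Fact~\ref{aus}, the module $B_I$ is semidualizing if and only if
$R\in\cata_{C_I}(A)$, that is, if and only if $M\in\cata_{C_I}(A)$. By
Corollary~\ref{MI}(b), this happens exactly when $I\in\G$.

(c) The module $M\oplus\Omega M$ is decomposable, so this follows from
Theorem~\ref{classify} and Corollary~\ref{SA}.

(d) The algebra $\Lambda\cong(k\ltimes k)\otimes(k\ltimes k)$ is smoothable by
Lemma~\ref{smooth}. The same lemma then applies in turn to $\Theta$, $S$, the
$A_j$, $A$, and $R$. \qed
\end{para}

\begin{para}\label{pfA}
\emph{Proof of Theorem~\ref{thmA}.}
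Apply Theorem~\ref{thmB} with $n=2$ and $\G=\{\emptyset,\{1\},\{2\}\}$. The
modules $B=B_{\{1\}}$, $B'=B_{\{2\}}$, and $C=B_{\{2\}}^\vee$ are
semidualizing, and
$$B\lotimes_RB'\simeq B_{\{1,2\}},\qquad\rhom_R(B,C)\simeq B_{\{1,2\}}^\vee.$$
Both right-hand sides are modules, and neither is semidualizing. With
Fact~\ref{refl}(a), this settles the case $d=0$.

Now let $d\geq1$, with $k$ algebraically closed. Lemma~\ref{curve} provides a
reduced complete local ring $Q_1$ of dimension $1$ and a regular element $s$
with $Q_1/(s)\cong R$. The ring $Q=Q_1[\![s_2,\ldots,s_d]\!]$ is reduced,
complete, and Cohen-Macaulay of dimension $d$, and $R$ is its quotient by a
regular sequence. In this situation $R\lotimes_Q-$ preserves semidualizing
complexes and their amplitudes, and every semidualizing $R$-complex arises in this
way~\cite[(2.9.4), (A.2)]{FST}. So $B$, $B'$, and $C$ lift to semidualizing
$Q$-modules $\widetilde B$, $\widetilde B'$, and $\widetilde C$, and
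$$R\lotimes_Q(\widetilde B\lotimes_Q\widetilde B')\simeq B_{\{1,2\}},\qquad
R\lotimes_Q\rhom_Q(\widetilde B,\widetilde C)\simeq B_{\{1,2\}}^\vee.$$
If $Z$ is a $Q$-complex with finitely generated homology modules, then
$\HH_i(R\lotimes_QZ)=0$ implies $\HH_i(Z)=0$. This follows from the long exact
sequences of Koszul homology and Nakayama's Lemma. Thus
$\widetilde B\lotimes_Q\widetilde B'$ and $\rhom_Q(\widetilde B,\widetilde C)$
are modules. They are not semidualizing, because their reductions are not.
Fact~\ref{refl}(a) completes the proof. \qed
\end{para}

\begin{para}\label{pfC}
\emph{Proof of Theorem~\ref{thmC}.}
(a) The field $k$ has one semidualizing module, and Theorem~\ref{thmB} gives a
ring with exactly $2|\G|$ of them. Since $|\G|$ can be any positive integer,
all the stated values occur.

For the converse, which is well known, it suffices to show that the involution
$X\mapsto X^\vee$ of $\s(R)$ has a fixed point only when $R$ is Gorenstein. If
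$X\cong X^\vee$, then $X\otimes_RX\cong R^\vee$. So the interchange of the two
factors is multiplication by an element of $R$, and it acts as a scalar on
$(k\otimes_RX)^{\otimes2}$. This forces $X$ to be cyclic. Hence $X\cong R$ and
$R\cong R^\vee$.

(b) Take $n=3$, and let $\G$ contain every subset except $\{2,3\}$. Let
$I\subseteq J$ be members of $\G$. As
$B_I\lotimes_RB_{J\smallsetminus I}\simeq B_J$, Fact~\ref{refl}(b) shows that
$B_I$ is $B_J$-reflexive if and only if $J\smallsetminus I\in\G$. So we may take
$X=B_{\{1\}}$, $Y=B_{\{1,2\}}$, and $Z=B_{\{1,2,3\}}$.

(c) Take $n=2$ and $\G=\{\emptyset,\{1,2\}\}$, and consider the maps
$A_1\to A\to R$ arising in~\ref{pfB}. The algebra $A=A_1\otimes A_2$ is free
over $A_1$. The complex $R\lotimes_AA^\vee\simeq B_{\{1,2\}}$ is semidualizing,
whereas
$$R\lotimes_{A_1}A_1^\vee\simeq R\lotimes_AC_{\{1\}}\simeq B_{\{1\}}$$
is not. By Fact~\ref{aus}, the G-dimension of $R$ is finite over $A$ and
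infinite over $A_1$. \qed
\end{para}

Let $C$ be semidualizing. In~\cite[(3.10)]{FST} it is asked whether a
homologically finite complex $X$ is semidualizing whenever one of
$C\lotimes_RX$, $\rhom_R(C,X)$, or $\rhom_R(X,C)$ is. All three answers are
negative.

\begin{ex}\label{cancel}
Take $n=2$ and $\G=\{\emptyset,\{2\},\{1,2\}\}$ in Theorem~\ref{thmB}. Set
$X=B_{\{1\}}$ and $C=B_{\{2\}}$. Then $C$ and $C^\vee$ are semidualizing, and so
are
$$C\lotimes_RX\simeq B_{\{1,2\}}\qquad\text{and}\qquad
\rhom_R(C,X^\vee)\simeq B_{\{1,2\}}^\vee\simeq\rhom_R(X,C^\vee).$$
However, neither $X$ nor $X^\vee$ is semidualizing.
\end{ex}

We end with the limits of the method.

\begin{disc}\label{open}
The conjecture of~\cite{ABS} remains open, and the rings of Theorem~\ref{thmB}
satisfy it. Indeed, after extension of $k$ they are quotients of reduced
complete local rings by a regular element, so $\ext^1_R(R^\vee,R)\neq0$
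by~\cite[(3.1)]{ABS}. Also, as in~\cite{JS1,JS2}, we need a unit of infinite
order; here it enters through~\eqref{distinct}. We do not know the answers to
Question~\ref{q}(b)--(d) for rings with finite residue field.
\end{disc}

\appendix
\section{Gradings and Smoothings}

We collect three standard arguments used in Sections~\ref{sec5} and~\ref{sec6}.
Here $k$ is algebraically closed. For the circle of ideas behind the first
lemma, see~\cite{GG}.

\begin{lem}\label{gradable}
Let $R$ be a finite-dimensional $\zz$-graded $k$-algebra. Every indecomposable
finite-dimensional $R$-module $X$ with $\ext^1_R(X,X)=0$ admits a grading.
\end{lem}

\begin{proof}
For $c\in k^\times$, let $\varphi_c$ be the automorphism of $R$ that multiplies
$R_i$ by $c^i$. By Voigt's lemma~\cite{Gab}, the vanishing of $\ext^1_R(X,X)$
implies that $X$ has an open orbit in the variety of $R$-module structures on
its underlying space. So the $c$ for which the twist of $X$ by $\varphi_c$ is
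isomorphic to $X$ form an open subgroup of $k^\times$, which must be all of
$k^\times$. Hence the linear algebraic group
$$\{(g,c)\in\operatorname{GL}_k(X)\times k^\times\mid
g(r\xi)=\varphi_c(r)g(\xi)\text{ for all }r\in R,\ \xi\in X\}$$
maps onto $k^\times$, and so does a maximal torus in it. Thus it has a
one-parameter subgroup $c\mapsto(g_c,c^e)$ with $e\geq1$. The weight spaces of
$g_c$ satisfy $R_jX^{(i)}\subseteq X^{(i+ej)}$. As $X$ is indecomposable, all
weights are congruent modulo $e$, and reindexing gives a grading.
\end{proof}

The commutative unital algebra structures on $k^\ell$ form an affine variety.
The reduced ones form an open subset, defined by the nonvanishing of the
discriminant. An algebra of dimension $\ell$ is \emph{smoothable} if it lies in
the closure of that subset.

\begin{lem}\label{smooth}
The algebras $k\ltimes k^r$ are smoothable. If $A$ and $A'$ are smoothable, then
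so are $A\otimes A'$ and $A\ltimes A^\vee$. If, in addition, $A$ is local and
$M$ is a finitely generated $A$-module, then $A\ltimes(M\oplus\Omega M)$ is
smoothable.
\end{lem}

\begin{proof}
The quotient of $k[s][x_1,\ldots,x_r]$ by the elements $x_i^2-sx_i$ and
$x_ix_j$ for $i\neq j$ is free over $k[s]$. Its fibre at $0$ is $k\ltimes k^r$,
and its other fibres are reduced.

The formation of $A\otimes A'$ and of $A\ltimes A^\vee$ is given by morphisms
of varieties of algebra structures. So we may assume that $A$ and $A'$ are
reduced. Then $A\otimes A'$ is reduced, and
$A\ltimes A^\vee\cong A\otimes(k\ltimes k)$ is a limit of reduced algebras.

Finally, take an exact sequence $0\to\Omega M\to A^r\to M\to0$, and let
$\widetilde M$ be the $A[s]$-submodule $\Omega M+sA^r[s]$ of $A^r[s]$. The
algebra $A[s]\ltimes\widetilde M$ is free of finite rank over $k[s]$. Its fibre
at $0$ is $A\ltimes(\Omega M\oplus M)$. Its other fibres are isomorphic to
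$A\otimes(k\ltimes k^r)$, which is smoothable.
\end{proof}

\begin{lem}\label{curve}
If an Artinian local $k$-algebra $R$ is smoothable, then $R\cong Q/(s)$ for a
reduced complete local $k$-algebra $Q$ of dimension $1$ and a $Q$-regular
element $s$.
\end{lem}

\begin{proof}
Choose an irreducible curve in the variety of algebra structures that passes
through $R$ and meets the reduced locus. Normalize it and complete at a point
over $R$. This yields a $k[\![s]\!]$-algebra $Q$ that is free of finite rank,
has nonzero discriminant, and satisfies $Q/(s)\cong R$. Then $Q$ is complete
local of dimension $1$, and it is reduced because it embeds in the \'etale
$k(\!(s)\!)$-algebra $Q[s^{-1}]$.
\end{proof}

\end{document}
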